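\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{q}[theorem]{Question}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hy}{\mathbb{H}^n}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\coker}{\operatorname{coker}}

\title{Thurston norms, least area, and entropy\\ of odd-dimensional hyperbolic manifolds}
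\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed hyperbolic manifold of odd dimension $n$ and let $\alpha\in H^1(M;\Z)$ be primitive. When $n=3$, the sum of the $L^2$-Betti numbers of $\ker\alpha$ is the Thurston norm of $\alpha$. We prove that for every odd $n$ this sum is comparable to the least area of a hypersurface dual to $\alpha$, with constants depending only on $n$. Consequently the Brock--Dunfield inequalities between the Thurston norm and the $L^2$-norm hold in all odd dimensions. The proof builds a random geodesic lamination carrying a definite fraction of a maximal flow, and computes its flux as an index.

We then bound the volume of a fibered hyperbolic manifold of any odd dimension by the Thurston norm times the entropy of the monodromy. This gives a lower bound on the product of the entropy and the best Lipschitz constant, answering a question of Han.
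\end{abstract}

\section{Introduction}

Mostow rigidity turns each geometric invariant of a closed hyperbolic manifold $M$ into a topological one, and we would like to know which topology it measures. For $\alpha\in H^1(M;\Z)$, let $\|\alpha\|_{L^1}$ be the infimum of $\int_M|\eta|$ over closed forms $\eta$ representing $\alpha$. By the coarea formula, this is the infimal area of a hypersurface dual to $\alpha$. In dimension three, Brock and Dunfield \cite{BD} show that it measures the Thurston norm:
\begin{equation}\label{eq three}
\pi\|\alpha\|_{Th}\le\|\alpha\|_{L^1}\le 2\pi\|\alpha\|_{Th}.
\end{equation}
This underlies their comparison of the Thurston norm with the $L^2$-norm, which refines that of Bergeron, \c{S}eng\"un and Venkatesh \cite{BSV}. It also underlies the inequalities of Han \cite{Han} involving short geodesics, Lipschitz maps and entropy. The proof of \eqref{eq three} uses the Gauss--Bonnet theorem on a minimal surface. In higher dimensions Connell and Wang \cite{CW} compare the $L^2$-norm with the simplicial norm, but the simplicial norm gives no lower bound on the Betti numbers of a dual hypersurface.

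Our main result extends \eqref{eq three} to all odd dimensions. Throughout, manifolds are oriented and $n=2k+1\ge3$. If $\alpha\ne0$ is $d$ times a primitive class, we put
\begin{equation}\label{eq def}
\|\alpha\|_{Th}=d\sum_{j}b_j^{(2)}\big(\ker(\alpha\colon\pi_1M\to\Z)\big).
\end{equation}
For $n=3$ this is the Thurston norm, by Friedl and L\"uck \cite{FL}. For a fibered class it is the total $L^2$-Betti number of the fiber. We keep the name in all dimensions, although we neither prove nor use the triangle inequality.

\begin{theorem}\label{main}
For every odd $n\ge3$ there are constants $c_n,C_n>0$ such that every closed hyperbolic $n$-manifold $M$ and every nonzero $\alpha\in H^1(M;\Z)$ satisfy
\[
c_n\|\alpha\|_{L^1}\le\|\alpha\|_{Th}\le C_n\|\alpha\|_{L^1}.
\]
\end{theorem}

The right-hand inequality is elementary, and the content is the left-hand one. No assumption is made on the volume, the injectivity radius, arithmeticity or cubulation. For $n\ge5$, we do not know of an earlier proof even that $\|\alpha\|_{Th}>0$ for every $M$ and $\alpha$. The Betti numbers in \eqref{eq def} are studied by Chen \cite{Ch}, who considers the conjecture that they vanish outside the middle degree and proves it for a class of arithmetic manifolds. Whenever that conjecture holds, Theorem \ref{main} says that the twisted $L^2$-Euler characteristic has sign $(-1)^k$ and size comparable to the least area. The closest earlier lower bounds that we know are those of Gromov \cite{Gr}, who uses signatures with flat coefficients to bound the topology of manifolds mapping with large degree to an even-dimensional hyperbolic manifold. Such a map is not available for a general hypersurface in $M$.

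The first corollary replaces the inequality $\mathrm{Area}\le2\pi|\chi|$.

\begin{cor}\label{cells}
Every cell decomposition of an embedded hypersurface dual to $\alpha$ has at least $c_n\|\alpha\|_{L^1}$ cells. Conversely, in a suitable finite cover of any degree $l$ large enough to make the injectivity radius at least $1$, the pullback of $\alpha$ is dual to a hypersurface with at most $C_nl\|\alpha\|_{L^1}$ cells.
\end{cor}

The second is the main theorem of \cite{BD} in all odd dimensions.

\begin{cor}\label{BDcor}
There is $C'_n$ such that, with $\iota=\min\{1,\inj(M)\}$,
\[
\frac{1}{C_n\sqrt{\vol(M)}}\|\alpha\|_{Th}\le\|\alpha\|_{L^2}\le\frac{C_n'}{\sqrt{\iota}}\|\alpha\|_{Th}.
\]
\end{cor}

Let $K$ be the least Lipschitz constant of a map $M\to\R/\Z$ in the class $\alpha$ \cite{DU,FLM}. For a fibered $3$-manifold with monodromy $\phi$, Han \cite{Han} deduces $K\cdot\ent_\phi>1/3$ from the volume bound of Kojima and McShane \cite{KM}, and asks whether this generalizes to higher dimensions. Let $\ent_\phi$ be the infimal topological entropy of a $C^\infty$ diffeomorphism isotopic to $\phi$. Let $t_n>0$ be the absolute value of the $L^2$-torsion per unit volume of hyperbolic $n$-manifolds \cite{HS,LS}, so that $t_3=1/6\pi$.

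\begin{theorem}\label{entropy}
Let $M$ be a finite-volume hyperbolic $n$-manifold whose compact core fibers over the circle, with connected fiber, monodromy $\phi$ and class $\alpha$. Then
\[
t_n\vol(M)\le\|\alpha\|_{Th}\cdot\ent_\phi .
\]
If $M$ is closed, then $K\cdot\ent_\phi\ge t_n/C_n$.
\end{theorem}

Cusped fibered examples exist for $n=5$ \cite{IMM} and $n=7$ \cite{Guo}. We know of no closed ones with $n>3$. The use of $L^2$-torsion for such bounds comes from the three-dimensional theory of the $L^2$-Alexander torsion; see \cite{Liu}.

We outline the proof of Theorem \ref{main}. Take a flat bundle $E$ whose $L^2$ de Rham complex on $\hy$ is exact with a spectral gap, as in \cite{BV}. If the complex stays exact after the norm is weighted by a function $e^{-v}$, then $v$ has an index across the level sets of $\alpha$. This index is at most $\dim E\cdot\|\alpha\|_{Th}$. When $v$ is steep along a sparse geodesic lamination and nearly flat elsewhere, the index is a nonzero multiple of the flux of the lamination. So we need a stretch lamination, in the sense of \cite{DU,FLM}, whose flux is comparable to $\|\alpha\|_{L^1}$. The stretch lamination of $\alpha$ itself need not have this property. We construct instead a random pair of a function and a lamination on $\hy$, whose law is $\pi_1M$-invariant. The function jumps across hyperplanes of an auxiliary arithmetic lattice unrelated to $M$, and the lamination is steered along a maximal flow.

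Our constants are not explicit. Equation \eqref{eq three} and the Gauss--Bonnet theorem for totally geodesic hypersurfaces suggest the following.

\begin{q}
Can one take $c_n=2/\vol(S^{n-1})$?
\end{q}

Section \ref{prelim} contains the upper bound and preliminaries. In Section \ref{index} we define and compute the index. In Section \ref{laminations} we construct the random lamination, and in Section \ref{proof} we prove Theorem \ref{main} and its corollaries. Section \ref{ent} treats entropy.

\section{Preliminaries}\label{prelim}

Let $G=\mathrm{SO}_0(n,1)$ and $M=\Gamma\backslash\hy$. Represent $\alpha$ by a smooth map $M\to\R/\Z$ with $0$ as a regular value, and let $u\colon\hy\to\R$ be its lift. Put $N=\ker\alpha$. The letter $C$ denotes constants depending only on $n$.

\subsection{The upper bound}

We use L\"uck's dimension function \cite[Chapter 6]{Lu}. It is additive on exact sequences and preserved by induction. For a directed system of finite-dimensional modules,
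\begin{equation}\label{eq colim}
\dim\varinjlim V_i=\sup_i\inf_{j\ge i}\dim\operatorname{im}(V_i\to V_j).
\end{equation}
For a space $X$ mapping to $M$, let $b_j^{(2)}(X)$ be the dimension of its homology with coefficients in the von Neumann algebra of $\Gamma$. If $\widehat M$ is the pullback of $\R\to\R/\Z$, then $\|\alpha\|_{Th}=\sum_jb_j^{(2)}(\widehat M)$. Both $\|\alpha\|_{Th}$ and $\|\alpha\|_{L^1}$ are homogeneous in $\alpha$, and both are multiplied by the degree in a finite cover.

\begin{lem}\label{upper}
If $\Sigma$ is a closed bicollared hypersurface dual to $\alpha$, then $\|\alpha\|_{Th}\le\sum_jb_j^{(2)}(\Sigma)$, which is at most the number of cells of $\Sigma$. If $\inj(M)\ge1$, there is such a $\Sigma$ with at most $C_n\|\alpha\|_{L^1}$ cells. Hence $\|\alpha\|_{Th}\le C_n\|\alpha\|_{L^1}$ for every $M$.
\end{lem}

\begin{proof}
Let $X_l\subset\widehat M$ lie between a lift of $\Sigma$ and its $l$-th translate. Gluing its two ends gives a finite cover $M_l$ of $M$. Closed odd-dimensional hyperbolic manifolds are $L^2$-acyclic \cite[Theorem 1.62]{Lu}. The exact sequence $H_j(\Sigma)\to H_j(X_l)\to H_j(M_l)$ therefore gives $b_j^{(2)}(X_l)\le b_j^{(2)}(\Sigma)$. The first claim follows from \eqref{eq colim}.

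If $\inj(M)\ge1$, choose a triangulation whose simplices have diameter at most $1$, with at most $C$ of them meeting any unit ball \cite{Bre}. Choose $u$ with $\int_M|du|\le2\|\alpha\|_{L^1}$. Assign to each vertex the average of $u$ over the unit ball about it, and extend linearly to a function $\bar u$. By the Poincar\'e inequality, the oscillations of $\bar u$ on the simplices of $M$ sum to at most $C\int_M|du|$. The same bound holds, up to a constant, for the number of cells of $\{\bar u\in\theta+\Z\}$ averaged over $\theta\in[0,1]$. Some generic $\theta$ gives $\Sigma$. The last claim follows by passing to a finite cover.
\end{proof}

From now until Section \ref{ent} we assume that $\alpha$ is primitive.

\subsection{A flat bundle with two spectral gaps}

Let $m=(k+3)^2$, and let $E$ be the irreducible complex representation of $G$ with highest weight $\lambda=(m,\dots,m,1)\in\Z^{k+1}$. Give the flat bundle $\hy\times E$ its standard $G$-invariant Hermitian metric. All forms and cochains in this section and the next take values in $E$. Put $\D=d+d^*$ and $\Delta=\D^2$.

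\begin{lem}\label{gap}
On $L^2(\hy)$ we have $\Delta\ge1$. On $p$-forms with $p\ne k,k+1$ we have $\Delta\ge2m$.
\end{lem}

\begin{proof}
By Kuga's lemma and the Plancherel theorem (see \cite{BW,BV,Ol}), the spectrum on $p$-forms is a union of rays $[c(\mu),\infty)$. Here $\mu$ runs over the highest weights of the $\mathrm{SO}(2k)$-types in $\Lambda^p\R^n\otimes E$, and
\[
c(\mu)=\sum_{i=1}^{k+1}(\lambda_i+k+1-i)^2-\sum_{i=1}^k(\mu_i+k-i)^2 .
\]
The weights of $E$ have entries of absolute value at most $m$. The weights of $\Lambda^p\R^n$ have entries $0,\pm1$, of which at most $\min(p,n-p)$ are nonzero. Thus $|\mu_i|\le m+1$ for all $i$, which gives $c(\mu)\ge1$. If $p\ne k,k+1$, then $|\mu_i|\le m$ for some $i$, which adds at least $2m$.
\end{proof}

For an oriented geodesic $\gamma$, let $r=r_\gamma$ be the distance to $\gamma$, and let $t=t_\gamma$ be the arclength parameter of the nearest point. Then $|dt|=1/\cosh r$, and the volume element is at most a constant times $e^{2kr}\,dr\,dt$. The next form is one of Kostant's harmonic cochains.

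\begin{lem}\label{form}
There is a closed and coclosed $k$-form $\varphi$ on $\hy$ with $|\varphi|=(e^t/\cosh r)^{k+1}$.
\end{lem}

\begin{proof}
Use the upper half-space $\R^{2k}\times\R_+$ with $\gamma$ vertical, so that the height is $y=e^t/\cosh r$. The stabilizer of $\gamma$ contains the dilations and a maximal torus of $\mathrm{SO}(2k)$. Among the extreme weight vectors of $E$ there is a vector $e$ whose norm along $\gamma$ is $y$ and whose torus weight has all entries $\pm m$. Choose complex coordinates on $\R^{2k}$ so that the weight of $dz_1\wedge\dots\wedge dz_k$ has the same signs. Put
\[
\varphi(x,y)=dz_1\wedge\dots\wedge dz_k\otimes n_xe,
\]
where $n_x\in G$ is the horizontal translation by $x$. This form is translation invariant, and its norm is a constant times $y^{k+1}$. Its torus weight has all entries $\pm(m+1)$. Along $\gamma$, the values of $d\varphi$ lie in $\Lambda^{k+1}\R^{2k}\otimes E$ and those of $d^*\varphi$ lie in $\Lambda^{k-1}\R^n\otimes E$. Neither space contains that weight, so both forms vanish.
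\end{proof}

\subsection{Random weights}

\begin{defi}
A \textbf{random weight} consists of a measure-preserving action of $\Gamma$ on a standard probability space $\Omega$ and a measurable family $v=(v_\omega)$ of uniformly Lipschitz functions on $\hy$. Each is defined up to an additive constant, and $dv_{g\omega}=g_*dv_\omega$. The weight is \textbf{discrete} if, after adding a bounded equivariant function, all differences of its values lie in $\lambda_0\Z$ for a fixed $\lambda_0>0$.
\end{defi}

Square-integrable forms or cochains on $\Omega\times\hy$ form Hilbert modules over $L^\infty(\Omega)\rtimes N$. Their endomorphisms are the bounded $N$-equivariant families of operators. The trace $\Tr$ is the expected trace over a fundamental domain for $N$. For such families, the words compact, Fredholm and index are meant in the sense of Breuer \cite{Br}. The index is real valued, homotopy invariant, additive under products, and unchanged by compact perturbations.

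Triangulate $M$ so that the image of $\{u=0\}$ is a subcomplex, and lift the triangulation to $\hy$. Let $A$ be the part of the coboundary operator between two finite sets of $N$-orbits of cells. It is a matrix over $\Z N$, with von Neumann rank $\rk A$. Let $A_v$ be the corresponding operator on $E$-valued cochains, conjugated by the values of $e^v$ at barycenters.

\begin{lem}\label{rank}
If $v$ is discrete, then $\rk A_v=\dim E\cdot\rk A$.
\end{lem}

\begin{proof}
For $v=0$ this is the theorem of Boschheidgen and Jaikin-Zapirain \cite{BJ}: over a sofic group, twisting by a finite-dimensional complex representation multiplies the rank of a matrix by its dimension. It applies because $N$ is residually finite.

In general, a bounded equivariant change of $v$ does not change the rank. So we may assume $A_v=A(e^{\lambda_0})$, where $A(z)$ is a Laurent polynomial of operators and $A(1)=A_0$. Conjugation by the unitaries $e^{i\theta v/\lambda_0}$ preserves the trace and takes $A(z)$ to $A(e^{\pm i\theta}z)$. Hence $\rk A(z)$ depends only on $|z|$.

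Multiply by a power of $z$ so that $A(z)$ is a polynomial, of degree $d$ say. For distinct $z_1,\dots,z_l$, the operator $\bigoplus A(z_i)$ is multiplication by $A(z)$ on polynomials modulo $\prod(z-z_i)$. On polynomials of degree less than $l-d$ no reduction occurs. Hence $\sum_i\rk A(z_i)=r_l+O(1)$, where $r_l$ does not depend on the $z_i$ and the error is bounded independently of $l$. Take all $z_i$ on one circle and let $l\to\infty$. This shows that the rank does not depend on the radius.
\end{proof}

\section{The index of a weight}\label{index}

For a bounded real $1$-form $\theta$, put $\cl(\theta)=\theta\wedge{}+\iota_\theta$, an operator of norm $\|\theta\|_\infty$. On forms of odd degree define
\[
T(\theta)=(\D+\cl(\theta))\D^{-1}=1+\cl(\theta)\D^{-1}.
\]
If $w$ is Lipschitz, then $\D+\cl(dw)$ is unitarily equivalent to the Hodge--Dirac operator of the complex $(e^wL^2,d)$. So $T(dw)$ is invertible exactly when this complex is exact.

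Fix an odd $g\in C_0(\R)$ with $g(x)=1/x$ for $|x|\ge1$. Then $\D^{-1}=g(\D)$ is a norm limit of operators $g_1(\D)$, with $g_1$ an odd Schwartz function whose Fourier transform has compact support. These operators have smooth $G$-invariant kernels and finite propagation. Restricted to a region with compact quotient, they are of trace class.

Let $U_\pm=\{\pm u\ge0\}$, and let $P$ be multiplication by the indicator function of $U_+$. Since $u$ is proper on $N\backslash\hy$, the commutator $[P,T(dv)]$ is compact for every random weight $v$. If $T(dv)$ is invertible, we can therefore define
\[
I(v)=\ind\big(PT(dv)P\big).
\]

\subsection{The index is bounded by the Thurston norm}

\begin{prop}\label{bound}
If $v$ is a discrete random weight and $T(dv)$ is invertible, then $|I(v)|\le\dim E\cdot\|\alpha\|_{Th}$.
\end{prop}

\begin{proof}
Let $X$ be $\hy$, $U_\pm$ or $S=\{u=0\}$. Write $H^*_{(2)}(X;v)$ for the unreduced cohomology of the cellular cochains on $X$ that lie in $e^v\ell^2$. Write $H^*_c(X;v)$ for the cohomology of those supported where $u$ is bounded. Let $\chi_{(2)}$ and $\chi_c$ be the alternating sums of the dimensions.

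We first show that
\begin{equation}\label{eq excision}
I(v)=\chi_{(2)}(U_+;v)-\chi_{(2)}(U_+;0).
\end{equation}
Let $\D_+$ be $\D$ on $U_+$ with absolute boundary conditions. For $h\in C_0(\R)$, the operator $h(\D_+)-Ph(\D)P$ is compact. Indeed, if the Fourier transform of $h$ has compact support, then by finite propagation speed the difference is supported near $S$, where both terms are compact by ellipticity. The general case follows by approximation.

Apply this to $h=g$, and to $h(x)=xg(x)-1$, which vanishes on the spectrum of $\D$. Modulo compact operators we get
\[
\D_+g(\D_+)\equiv1,\qquad(\D_++\cl(dv))\,g(\D_+)\equiv PT(dv)P .
\]
So $\D_+$ and $\D_++\cl(dv)$ are Fredholm from even to odd forms, and their indices differ by $I(v)$. These indices are the Euler characteristics of the unweighted and weighted $L^2$ de Rham complexes of $U_+$.

By the $L^2$ de Rham theorem for manifolds of bounded geometry \cite{Do,Sch}, the de Rham and cellular complexes have the same cohomology. Its proof is local and equivariant. It applies here because the metric $e^{-2v}|\cdot|^2$ on $E$ varies boundedly over each cell. This proves \eqref{eq excision}. It also gives $H^*_{(2)}(\hy;v)=0$.

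Next, $H_c^j(X;v)$ is a direct limit of cohomology groups of cocompact slabs. By \eqref{eq colim}, its dimension is determined by the ranks of operators of the form $A_v$. By Lemma \ref{rank} it does not depend on $v$. By the same lemma and Poincar\'e duality on slabs,
\begin{equation}\label{eq dual}
\dim H_c^j(\hy;v)=\dim E\cdot b^{(2)}_{n-j}(N),
\end{equation}
which is finite by Lemma \ref{upper}.

Since $H^*_{(2)}(\hy;v)=0$, the Mayer--Vietoris sequence gives an isomorphism
\[
H^j_{(2)}(U_+;v)\oplus H^j_{(2)}(U_-;v)\cong H^j_{(2)}(S;v)=H^j_c(S;v).
\]
Let $\phi^j_\pm\colon H_c^j(U_\pm;v)\to H^j_{(2)}(U_\pm;v)$ be the natural maps. Under this isomorphism, $\phi_+^j\oplus\phi_-^j$ is the restriction map in the Mayer--Vietoris sequence for $H_c^*$. That sequence shows that all the dimensions involved are finite, and that
\[
\kappa_j(v):=\dim\ker\phi_+^j+\dim\coker\phi_+^{j-1}
\]
satisfies $0\le\kappa_j(v)\le\dim H_c^j(\hy;v)$. Moreover
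\[
\chi_c(U_+;v)-\chi_{(2)}(U_+;v)=\sum_j(-1)^j\kappa_j(v).
\]
All of this also holds for $v=0$, by Lemma \ref{gap}. Subtracting the two identities gives $I(v)=\sum_j(-1)^j(\kappa_j(0)-\kappa_j(v))$. Now use \eqref{eq dual}.
\end{proof}

\subsection{One geodesic}

Fix an oriented geodesic, and let $P_0$ be multiplication by the indicator function of $\{t>0\}$. In this subsection compactness and index have their ordinary meaning.

\begin{prop}\label{model}
There is $s\in(k+1,k+2)$ such that $T(s\,dt)$ is invertible and the integer $q=\ind(P_0T(s\,dt)P_0)$ is nonzero.
\end{prop}

\begin{proof}
We have $e^{-\zeta t}\D e^{\zeta t}=\D+\zeta J$, where $J=dt\wedge{}-\iota_{dt}$. Translations along the geodesic commute with $\D$ and $J$. The Fourier transform in $t$ decomposes $\D$ into invertible operators $\D_\tau=\D_0+i\tau J$ on a cross-section.

Since $|dt|\to0$ as $r\to\infty$, the operator $J\D^{-1}$ is a norm limit of translation-invariant operators whose kernels are bounded and supported where $r$, $r'$ and $|t-t'|$ are bounded. So $J\D_\tau^{-1}$ is compact, and its norm tends to $0$ as $|\tau|\to\infty$. By the analytic Fredholm theorem, $\D_0+\zeta J$ is invertible outside a discrete set of $\zeta$. Only finitely many points of that set have $|\operatorname{Re}\zeta|\le k+2$.

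Choose $s\in(k+1,k+2)$ which is not the real part of any of them. Then $\D$, and hence $\Delta$, is an isomorphism between the Sobolev spaces weighted by $e^{st}$. So $d^*\Delta^{-1}$ contracts the complex $(e^{st}L^2,d)$, and $T(s\,dt)$ is invertible.

Put $w=s\max(t,0)$. Then $T(dw)=1+P_0(T(s\,dt)-1)$, and $[P_0,T(s\,dt)]$ is compact. So $T(dw)$ is Fredholm with index $q$. Thus $(e^wL^2,d)$ has closed ranges and finite-dimensional cohomology $H^*$, with Euler characteristic $q$. It suffices to show that $H^k\ne0$ and that $H^p=0$ for $p\ne k$.

For a compactly supported form $\eta$ we have
\[
\operatorname{Re}\langle\D(e^{w}\eta),\D(e^{-w}\eta)\rangle=\|\D\eta\|^2-\big\||dw|\,\eta\big\|^2 .
\]
Let $p\ne k,k+1$. Since $s^2<2m$, Lemma \ref{gap} and the Lax--Milgram lemma show that $\Delta$ is an isomorphism from $e^wW^{1,2}$ to $e^wW^{-1,2}$ on $p$-forms. As $w\ge0$, its inverse extends the $L^2$ inverse. By density, every $p$-form with $\eta,d\eta\in e^wL^2$ satisfies
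\begin{equation}\label{eq hodge}
\eta=d(d^*\Delta^{-1}\eta)+\Delta^{-1}d^*(d\eta).
\end{equation}
In particular $H^p=0$.

Let $\eta\in e^wL^2$ be a closed $(k+1)$-form. Take compactly supported cutoffs $\chi_i\to1$ with bounded gradient. By \eqref{eq hodge} in degree $k+2$, the forms
\[
\eta_i=\chi_i\eta-d^*\Delta^{-1}(d\chi_i\wedge\eta)
\]
are closed and converge to $\eta$ in $e^wL^2$. They lie in $L^2$, so they are exact by Lemma \ref{gap}. The range of $d$ is closed, so $H^{k+1}=0$.

Finally, the form $\varphi$ of Lemma \ref{form} lies in $e^wL^2$, because $s>k+1$ and $2(k+1)>2k$. Suppose $\varphi=d\eta$ with $\eta\in e^wL^2$. Since $d^*\varphi=0$, equation \eqref{eq hodge} in degree $k-1$ shows that $\eta$ is exact, so $\varphi=0$. This contradiction gives $H^k\ne0$.
\end{proof}

\subsection{Many geodesics}

Fix $s$ and $q$ as above, and put $\epsilon=\frac1{10}\|T(s\,dt)^{-1}\|^{-1}$. Choose $g_1$ with $s\|g_1(\D)-\D^{-1}\|\le\epsilon$. Choose $\rho$ larger than the propagation of $g_1(\D)$ and such that $s/\cosh\rho\le\epsilon$. These choices depend only on $n$. For an oriented geodesic $\gamma$, put $\theta_\gamma=1_{\{r_\gamma\le\rho\}}\,s\,dt_\gamma$.

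\begin{defi}\label{stretch}
A \textbf{random stretch lamination} is a discrete random weight $v$ together with an equivariant measurable family $\mathcal L=(\mathcal L_\omega)$ of sets of oriented geodesics, such that distinct leaves are more than $4\rho$ apart and
\[
\Big\|dv-\sum_{\gamma\in\mathcal L}\theta_\gamma\Big\|_\infty\le2\epsilon .
\]
Its \textbf{flux} is $\Phi=\E\int_{\mathcal L\cap\mathcal F}du$, where $\mathcal F$ is a fundamental domain for $\Gamma$.
\end{defi}

We use the mass transport principle in the following form. For an integrable equivariant random function of two points of $\hy$, the expected integral is the same whichever point is restricted to $\mathcal F$.

\begin{prop}\label{flux}
For a random stretch lamination, $T(dv)$ is invertible and $I(v)=q\Phi$.
\end{prop}

\begin{proof}
Put $Q_\gamma=\cl(\theta_\gamma)g_1(\D)$. Then $\|1+Q_\gamma-T(s\,dt_\gamma)\|\le2\epsilon$. So $1+Q_\gamma$ has an inverse $1+S_\gamma$ of norm at most $1/8\epsilon$, and its compression to $\{t_\gamma>0\}$ has index $q$. The kernels of $Q_\gamma$ and $S_\gamma$ are supported in the $2\rho$-neighborhood of $\gamma$. These neighborhoods are disjoint, so $T'=1+\sum_\gamma Q_\gamma$ is block diagonal, with inverse of norm at most $1/8\epsilon$. Since $\|T(dv)-T'\|\le3\epsilon$, the segment from $T'$ to $T(dv)$ consists of invertible operators. Hence $I(v)=\ind(PT'P)$.

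The commutator $[T',P]$ is of trace class, so the index equals $\Tr(T'^{-1}[T',P])$. Put
\[
\kappa_\gamma(x,y)=\operatorname{tr}\big(S_\gamma(x,y)Q_\gamma(y,x)\big).
\]
This function is locally integrable and invariant under translations along $\gamma$. It vanishes unless $x,y$ are within $2\rho$ of $\gamma$ and within $\rho$ of each other. The trace formula reads
\[
I(v)=\E\int_{x\in N\backslash\hy}\int_y\sum_\gamma\kappa_\gamma(x,y)\big(1_{U_+}(x)-1_{U_+}(y)\big).
\]
The index is unchanged if $U_+$ is replaced by $\{u\ge\theta\}$. Average over $\theta\in[0,1]$ and sum over the deck group $\Gamma/N$ to get
\begin{equation}\label{eq kappa}
I(v)=\E\int_{x\in\mathcal F}\int_y\sum_\gamma\kappa_\gamma(x,y)\big(u(x)-u(y)\big).
\end{equation}

Since $S_\gamma$ and $Q_\gamma$ commute, $\int_y\kappa_\gamma(x,y)=\int_y\kappa_\gamma(y,x)$. By mass transport, adding a bounded equivariant function to $u$ does not change \eqref{eq kappa}. So near each leaf we may replace $u(x)$ by $u(\gamma(t_\gamma(x)))$. Let $\kappa(t-t')$ be the result of integrating $\kappa_\gamma$ over the two cross-sections. By mass transport again,
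\[
I(v)=\E\sum_\gamma\int_{\gamma(t)\in\mathcal F}\int_\R\kappa(\tau)\big(u(\gamma(t))-u(\gamma(t-\tau))\big)\,d\tau\,dt=\Phi\int_\R\tau\kappa(\tau)\,d\tau .
\]
The same trace formula for the single operator $1+Q_\gamma$ and the projection $P_0$ gives
\[
q=\iint\kappa(t-t')(1_{t>0}-1_{t'>0})\,dt\,dt'=\int_\R\tau\kappa(\tau)\,d\tau .\qedhere
\]
\end{proof}

\section{Random stretch laminations}\label{laminations}

In this section we prove the following.

\begin{prop}\label{exist}
There is $c>0$, depending only on $n$, such that for all $M$ and $\alpha$ there is a random stretch lamination with $\Phi\ge c\|\alpha\|_{L^1}$.
\end{prop}

\subsection{Trees and walls in an auxiliary lattice}

Fix a torsion-free cocompact arithmetic lattice $\Lambda_0<G$ of simplest type. It has a hyperplane $W$ whose side-preserving stabilizer $B_0$ acts cocompactly on $W$. By Bergeron, Haglund and Wise \cite{BHW}, every convex cocompact subgroup of $\Lambda_0$ is an intersection of subgroups of finite index.

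Choose $x\in\Lambda_0$ whose axis crosses $W$ transversely, at a point $o$. Co-orient $W$ by the direction of $x$. Choose $y\in\Lambda_0$ not preserving this axis.

Call a word \emph{admissible} if its syllables are powers $x^j$ with $|j|\ge L_0$ and elements $b\in B_0$ with $d(o,bo)\ge L_0$, where consecutive $x$-syllables are separated by $y^{\pm1}$ and no two $B_0$-syllables are consecutive. Its prefixes move $o$ to the corners of a broken geodesic. If the word begins or ends with an $x$-syllable, we allow this path to be prolonged by any segment in the translate of $W$ at that end.

The axis of $x$ shares no endpoint with $W$ or with its own translates by $y^{\pm1}$. So the Gromov products at the corners are uniformly bounded. The local-to-global principle for quasigeodesics gives $L_0$ and $\delta$ with the following property, for finite or infinite admissible words:
\begin{equation}\label{eq broken}
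\text{the geodesic with the same ends passes within $\delta$ of all corners, in order.}
\end{equation}

For $L\ge L_0$ put
\[
a_1=x^Lyx^{3L},\qquad a_2=x^{3L}yx^L,\qquad H=\langle a_1,a_2\rangle,\qquad R=4L\,\ell(x),
\]
where $\ell(x)$ is the translation length. Every reduced word in $a_1,a_2$ is admissible after merging adjacent powers of $x$. So for large $L$ the group $H$ is free and convex cocompact.

A \emph{thread} is a sequence $(z_j)_{j\in\Z}$ in $G$, up to shift, with $z_{j+1}\in\{z_ja_1,z_ja_2\}$. By \eqref{eq broken}, the points $z_jo$ lie within $\delta$ of an oriented geodesic $\gamma$. Their parameters $t_j=t_\gamma(z_jo)$ satisfy $t_{j+1}-t_j=R+O(1)$, with an error independent of $L$.

The geodesic from $z_io$ to any point of $z_jW$ passes within $\delta$ of $z_jo$ when $i\ne j$. So $z_jW$ projects into a bounded interval about $t_j$. For large $L$, the geodesic $\gamma$ crosses $z_jW$ in the positive direction.

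Let $f_\gamma$ be the piecewise linear function with $f_\gamma(t_j)=sRj$. Fix $L$ so large that the above statements hold and
\begin{equation}\label{eq slope}
|f_\gamma'-s|\le\min(\epsilon,s).
\end{equation}
Let $H_l$ denote the ball of radius $l$ in $H$. The next lemma is a form of the combination theorem for quasiconvex subgroups \cite{Gi}.

\begin{lem}\label{lattice}
For every $D$ there are an integer $l\geq 1$ and finite-index subgroups $B<B_0$ and $\Lambda<\Lambda_0$ such that $\langle H,B\rangle=H*B<\Lambda$, and for $g\in\Lambda$:
\begin{enumerate}
\item if $d(o,go)\le D$, then $g\in H_l$;
\item if $d(o,gW)\le D$, then $g\in H_lB$;
\item if $d(W,gW)\le D$, then $g\in BH_lB$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $B$ so that its nontrivial elements move $o$ much farther than $D+L_0+\delta$. Reduced words in $H*B$ are admissible. By \eqref{eq broken}, $H*B$ embeds as a convex cocompact subgroup, and (1)--(3) hold for its elements when $l$ is large.

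By separability, choose $\Lambda\supset H*B$ so that each element of $\Lambda$ moving $o$ at most $D+2\operatorname{diam}(B\backslash W)$ lies in $H*B$. An element as in (1), (2) or (3) can be multiplied on both sides by elements of $B$ so that it moves $o$ at most this far. So it lies in $H*B$.
\end{proof}

\subsection{A maximal flow on the trees}

The group $H$ is very thin in $G$. We show that its two generators nevertheless detect the $L^1$-norm. The following lemma is in the spirit of Shalom \cite{Sh}, and the tensor power argument in its proof is Nevo's \cite{Ne}.

\begin{lem}\label{negtype}
Every continuous real function $\psi$ on $G$ that is conditionally of negative type satisfies $\psi(g)\le C(\psi(a_1)+\psi(a_2))$ whenever $d(o,go)\le1$.
\end{lem}

\begin{proof}
For a vector $f$ in a unitary representation $\pi$, put $e(f)^2=\sum_i\|\pi(a_i)f-f\|^2$. By Schoenberg's theorem applied to $e^{-t\psi}$ as $t\to0$, it suffices to prove
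\begin{equation}\label{eq rep}
\|\pi(g)f-f\|\le C\,e(f).
\end{equation}
By direct integral decomposition we may assume that $\pi$ is irreducible and nontrivial.

We first make a general observation. Suppose a representation has a dense set of vectors whose matrix coefficients lie in $L^p(G)$. For an integer $j\ge p/4$, the representation $(\pi\otimes\bar\pi)^{\otimes j}$ embeds in a multiple of $L^2(G)$. Its restriction to $H$ therefore embeds in a multiple of $\ell^2(H)$. For a unit vector $f$ we have $e((f\otimes\bar f)^{\otimes j})^2\le2j\,e(f)^2$. Since $H$ is not amenable,
\begin{equation}\label{eq nevo}
\|f\|^2\le Cp\,e(f)^2 .
\end{equation}

Let $\pi_\sigma$, $0<\sigma<k$, be the spherical complementary series, with spherical function $\phi_\sigma(g)\asymp e^{-\sigma d(o,go)}$. We use the description of the unitary dual of $G$ \cite{Hi}; see also \cite[\S2]{Sh}. The observation applies to $\pi_\sigma$ with $p=C/\sigma$. It applies to all other nontrivial irreducible representations with a uniform $p$. So \eqref{eq rep} remains to be proved only for $\pi_\sigma$ with $\sigma$ small.

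Write $f=f_0+f_1$, where $f_0$ is spherical and $f_1$ is orthogonal to the spherical vector. For $g$ in a fixed compact set, \eqref{eq nevo} gives
\[
\|\pi(g)f_0-f_0\|^2=2(1-\phi_\sigma(g))\|f_0\|^2\le C\sigma\|f\|^2\le C\,e(f)^2 .
\]
In particular $e(f_1)\le Ce(f)$. It remains to show that $\|f_1\|\le Ce(f_1)$.

Let $\beta$ be the Crofton cocycle of $G$ in $L^2$ of the space of half-spaces, normalized by $\|\beta(g)\|^2=d(o,go)$. Let $\Pi_0$ be the representation on $L^2$ of the associated Gaussian probability space, and regard $\beta(g)$ as a Gaussian variable. Compactly supported functions on the space of half-spaces have matrix coefficients $O(e^{-d(o,go)})$. So \eqref{eq nevo} holds with a fixed $p$ on the orthogonal complement of the constants in $\Pi_0$.

The representation $\Pi_\sigma(g)=e^{i\sqrt{2\sigma}\beta(g)}\Pi_0(g)$ has the spherical vector $1$, with matrix coefficient $e^{-\sigma d(o,go)}$. Write this function as an average of positive definite spherical functions, and let $d(o,go)\to\infty$. The averaging measure can have no mass on $\phi_{\sigma'}$ with $\sigma'<\sigma$, and it must have an atom at $\phi_\sigma$. Hence $\pi_\sigma$ embeds in $\Pi_\sigma$, and there $f_1\perp1$.

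Normalize $\|f_1\|=1$. The function $|f_1|$ is moved at most $e(f_1)$ by each $\Pi_0(a_i)$. So it is within $Ce(f_1)$ of the constant $1$. It follows that
\[
\|\Pi_0(a_i)f_1-f_1\|\le e(f_1)+\big\|(e^{i\sqrt{2\sigma}\beta(a_i)}-1)\,\Pi_0(a_i)|f_1|\big\|\le C\big(e(f_1)+\sqrt\sigma\big).
\]
Since $f_1\perp1$, we get $1\le C(e(f_1)+\sqrt\sigma)$. For small $\sigma$ this is the desired bound.
\end{proof}

Let $Z=\Gamma\backslash G$, with Haar measure of total mass $\vol(M)$. Regard $u$ as a function on $G$ by $u(z)=u(zo)$. For a function $F$ on $G$ put $\nabla_iF(z)=F(za_i)-F(z)$. The functions $\nabla_iu$ descend to $Z$.

\begin{lem}\label{flow}
There are measurable functions $p_1,p_2\colon Z\to[0,1]$ with
\[
p_1(z)+p_2(z)=p_1(za_1^{-1})+p_2(za_2^{-1})\quad\text{and}\quad\sum_i\int_Zp_i\nabla_iu\ge\frac1C\|\alpha\|_{L^1}.
\]
\end{lem}

\begin{proof}
Let $F=u+h$ with $h\in L^1(Z)$. Since $L^1$ has negative type, Lemma \ref{negtype} applies to
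\[
\psi(g)=\int_Z|F(zg)-F(z)|\,dz .
\]
Convolve $F$ on the right with a fixed smooth probability density, supported in $\{d(o,go)\le1\}$ and invariant on both sides under the stabilizer of $o$. The result is a smooth function $\bar F$ on $\hy$ whose differential descends to $M$ and represents $\alpha$. Differentiating the density gives
\[
\|\alpha\|_{L^1}\le\int_M|d\bar F|\le C\sup_{d(o,go)\le1}\psi(g)\le C\sum_i\int_Z|\nabla_i(u+h)| .
\]
So in $L^1(Z)^2$ the pair $(\nabla_1u,\nabla_2u)$ has distance at least $\|\alpha\|_{L^1}/C$ from the subspace of pairs $(\nabla_1h,\nabla_2h)$. By the Hahn--Banach theorem there are $q_i\colon Z\to[-1,1]$ annihilating this subspace, with $\sum_i\int q_i\nabla_iu\ge\|\alpha\|_{L^1}/C$. Annihilating the subspace is the conservation law in the statement.

The map $g\mapsto\int_Z(u(zg)-u(z))\,dz$ is a continuous homomorphism $G\to\R$, so it vanishes. Hence $p_i=(1+q_i)/2$ has the required properties.
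\end{proof}

\subsection{Making the threads disjoint}

We use the following standard fact. Suppose that a probability law is given at each node of a countable forest, and a coupling of the two laws is given on each edge. Then there is a unique Markov field with these vertex and edge marginals. It is built outward from a root in each component, and does not depend on the roots.

\begin{lem}\label{packing}
Let $\nu$ be a measure on labeled subtrees of a locally finite tree, such that the subtrees containing any given vertex have mass at most $1/2$. Then there is a canonical random family of pairwise disjoint subtrees with intensity $\nu$.
\end{lem}

\begin{proof}
The state of a vertex $z$ is a subtree containing $z$, distributed according to $\nu$, or the empty set with the remaining probability. Couple the states at adjacent vertices $z,z'$ as follows. They are equal on the part of $\nu$ given by subtrees containing both vertices. On the complementary event they are conditionally independent. In the resulting Markov field, the subtree at $z$ is also the state of each of its vertices. So the subtrees that occur are disjoint.
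\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
We will choose constants $R'\ll R''\ll D$, in this order and depending only on $n$. Take $\Lambda$, $B$ and $l$ from Lemma \ref{lattice}, and put $\eta=5^{-l}/4$.

\emph{Step 1: the random configuration.} Choose a coset $g\Lambda\in G/\Lambda$ by Haar probability measure. Call its elements \emph{vertices}. The cosets $zH$ of vertices are \emph{trees}, with directed edges from $z$ to $za_i$. The cosets $zB$ are \emph{walls}, and $zB$ determines the co-oriented hyperplane $zW$. Each vertex joins one tree to one wall. Since $\langle H,B\rangle=H*B$, the resulting incidence graph is a forest.

On each tree, $\eta p_i$ is a flow satisfying the conservation law. It decomposes canonically into a measure on threads: from a vertex, continue forward and backward along edges chosen with probabilities proportional to the flow. The threads through the edge $(z,za_i)$ have mass $\eta p_i(z)$. In addition, give the single vertex $z$ mass $\eta(2-p_1(z)-p_2(z))$. Call these threads and single vertices \emph{cores}. The cores through each vertex have total mass exactly $2\eta$.

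Apply Lemma \ref{packing} to the $l$-neighborhoods of the cores in the tree, labeled by their cores. Its hypothesis holds because $2\eta\cdot5^l\le1/2$. We obtain a random family of cores with disjoint $l$-neighborhoods. Call a vertex \emph{marked} if it lies on a chosen core. This happens with probability exactly $2\eta$.

Now form a Markov field on the incidence forest. The state of a tree is its random family of cores. A wall is \emph{heavy} with probability $2\eta$. Along the incidence given by a vertex $z$, we require that $zB$ is heavy if and only if $z$ is marked.

Let $\Omega$ be the space of cosets $g\Lambda$ equipped with such a configuration. The construction is canonical and the $p_i$ are left $\Gamma$-invariant. So $\Gamma$ preserves the probability measure on $\Omega$. Let $\mathcal L$ be the set of geodesics of the chosen threads.

Every point of a leaf is within $R+O(1)$ of a vertex of its thread. For large $D$, parts (1)--(3) of Lemma \ref{lattice} and the disjointness of the $l$-neighborhoods give, respectively:
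\begin{enumerate}
\item[(a)] distinct leaves are more than $D/2$ apart;
\item[(b)] a heavy wall within $D/2$ of a leaf is one of the walls $z_jB$ of its thread;
\item[(c)] two distinct heavy walls within $D$ of each other are walls of one chosen thread.
\end{enumerate}

The broken path of a thread stays within bounded distance of its geodesic. By mass transport they have the same flux. Unfolding the integral over $G/\Lambda$ and using Lemma \ref{flow}, we get
\begin{equation}\label{eq flux}
\Phi=\frac{\eta}{\vol(\Lambda\backslash\hy)}\sum_i\int_Zp_i\nabla_iu\ge c\|\alpha\|_{L^1}.
\end{equation}

\emph{Step 2: the weight.} Let $\xi\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, with $|\xi'|\le1$. For a wall $V$, let $d_V$ be the signed distance to its hyperplane. Put
\[
v_1=sR\sum_{V\text{ heavy}}\xi(d_V/R').
\]
This is well defined up to an additive constant, since the walls are locally finite. Choose $R'$ so that $sR/R'\le\epsilon/2$. Each summand then has gradient at most $\epsilon/2$.

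For a leaf $\gamma$ with thread $(z_j)$, let $v_\gamma$ be the part of this sum coming from its own walls, normalized as
\[
v_\gamma=sR\sum_j\big(\xi(d_{z_jB}/R')-1_{j<0}\big).
\]
The hyperplane $z_jW$ projects into a bounded interval about $t_j$, and $\gamma$ crosses it positively. Therefore
\[
|f_\gamma\circ t_\gamma-v_\gamma|\le C(R')\quad\text{on all of }\hy .
\]
The difference on the left does not depend on how the thread is indexed.

By \eqref{eq broken}, a point within $R'$ of two walls of one thread is within $3R'+2\delta$ of its leaf. Take $R''$ larger than this and larger than $\rho$. Let $\chi\colon\R\to[0,1]$ equal $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, with $|\chi'|\le2$. Define
\[
v=v_1+\sum_{\gamma\in\mathcal L}\chi(r_\gamma/R'')\,\big(f_\gamma\circ t_\gamma-v_\gamma\big).
\]
Take $D/2>4R''+R'$. By (a), the added terms have disjoint supports, and distinct leaves are more than $4\rho$ apart. By (b), $dv_1=dv_\gamma$ where $r_\gamma\le2R''$. By (c), a point at distance at least $R''$ from all leaves is within $R'$ of at most one heavy wall. We estimate $dv$ in three regions.

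Where $r_\gamma\le R''$, we have $dv=f_\gamma'\,dt_\gamma$. By \eqref{eq slope} and the choice of $\rho$, this gives $|dv-\theta_\gamma|\le2\epsilon$.

Where $R''\le r_\gamma\le2R''$, we have
\[
|dv|\le\frac\epsilon2+\frac{2s}{\cosh R''}+\frac{2C(R')}{R''},
\]
which is at most $\epsilon$ once $R''$ is large.

Everywhere else, $|dv|=|dv_1|\le\epsilon/2$.

Finally, $v$ differs by a bounded equivariant function from the step function that jumps by $sR$ across each heavy wall. So $v$ is discrete, and $(v,\mathcal L)$ is a random stretch lamination. The lattice $\Lambda$ and the number $\eta$ depend only on $n$. Hence so does the constant in \eqref{eq flux}.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{proof}

The upper bound is Lemma \ref{upper}. For the lower bound, by homogeneity we may assume that $\alpha$ is primitive. Take the random stretch lamination of Proposition \ref{exist}. By Propositions \ref{bound} and \ref{flux}, and because $q$ is a nonzero integer,
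\[
\dim E\cdot\|\alpha\|_{Th}\ge|I(v)|=|q|\,\Phi\ge c\|\alpha\|_{L^1}.
\]
Since $E$ and $c$ depend only on $n$, this proves Theorem \ref{main}.\qed

\medskip
Corollary \ref{cells} follows from Theorem \ref{main} and Lemma \ref{upper}.

\begin{proof}[Proof of Corollary \ref{BDcor}]
The first inequality follows from Theorem \ref{main} and the Cauchy--Schwarz inequality $\|\alpha\|_{L^1}\le\sqrt{\vol(M)}\,\|\alpha\|_{L^2}$.

For the second we follow \cite{BD}. Let $h$ be the harmonic representative of $\alpha$. For any other representative $\eta$,
\[
\|h\|_{L^2}^2=\int_M\eta\wedge*h\le\|h\|_{L^\infty}\int_M|\eta| .
\]
By the Margulis lemma, a ball in $\hy$ of a fixed small radius maps to $M$ with multiplicity at most $C/\iota$. The mean value inequality on this ball gives $\|h\|_{L^\infty}\le C\iota^{-1/2}\|h\|_{L^2}$. Thus $\|\alpha\|_{L^2}\le C\iota^{-1/2}\|\alpha\|_{L^1}$, and Theorem \ref{main} applies.
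\end{proof}

\begin{rem}
By Lemma \ref{upper} and L\"uck approximation \cite[Chapter 13]{Lu}, Theorem \ref{main} also has a formulation in terms of ordinary homology. Let $\Sigma$ be dual to $\alpha$, and let $\Sigma_i$ be its preimages in an exhausting tower of regular covers of degrees $l_i$. Then
\[
\lim_{i\to\infty}\frac{\dim H_*(\Sigma_i;\mathbb Q)}{l_i}\ge c_n\|\alpha\|_{L^1}.
\]
\end{rem}

\section{Volume, entropy, and the Lipschitz constant}\label{ent}

\begin{proof}[Proof of Theorem \ref{entropy}]
Let $F$ be the fiber, so that $N=\pi_1F$, and let $\phi$ be any $C^\infty$ representative of the monodromy. The $L^2$ chain complex of $M$ is the mapping cone of $1-A$, where $A$ is an endomorphism of $\ell^2(\Gamma)\otimes_{\Z N}C_*(\widetilde F)$. It is the monodromy multiplied by an element of $\Gamma$ on which $\alpha$ is $1$. Let $A_j$ be the map induced on reduced homology in degree $j$. That homology has dimension $b_j^{(2)}(N)$.

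The manifold $M$ is $L^2$-acyclic. All the complexes are of determinant class, because $\Gamma$ is residually finite \cite[Chapter 13]{Lu}. The formula for the torsion of a mapping cone \cite[Theorem 3.35]{Lu} and the computation of the $L^2$-torsion \cite{HS,LS} give
\[
t_n\vol(M)=\Big|\sum_j(-1)^j\log\det(1-A_j)\Big|,
\]
where $\det$ is the Fuglede--Kadison determinant.

For $|z|=1$, the trace-preserving automorphism $g\mapsto z^{\alpha(g)}g$ takes $A_j$ to $zA_j$. So the Brown measure $\mu_j$ of $A_j$ is rotation invariant. It has mass $b_j^{(2)}(N)$ and is supported in the disk of radius $r_j$, the spectral radius of $A_j$. Hence
\[
0\le\log\det(1-A_j)=\int\log^+|\zeta|\,d\mu_j(\zeta)\le b_j^{(2)}(N)\log^+r_j .
\]

To bound $r_j$, fix a smooth triangulation of $F$ with smooth Whitney forms. The map $A_j^l$ is induced by any equivariant chain approximation of $\phi^l$. Take the one whose coefficient from $\sigma$ to $\sigma'$ is the integral of the Whitney form of $\sigma'$ over the lift of $\phi^l(\sigma)$. The absolute values of these coefficients sum to at most a constant, independent of $l$, times the $j$-volume of $\phi^l(\sigma)$. This sum bounds the operator norm up to a constant.

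By Yomdin's theorem \cite{Yo}, the exponential growth rate of these volumes is at most the topological entropy $h_{top}(\phi)$. Therefore $\log^+r_j\le h_{top}(\phi)$. Summing over $j$ and taking the infimum over $\phi$ gives $t_n\vol(M)\le\|\alpha\|_{Th}\ent_\phi$.

If $M$ is closed, then $\|\alpha\|_{Th}\le C_n\|\alpha\|_{L^1}\le C_nK\vol(M)$. Cancelling the volume gives $K\cdot\ent_\phi\ge t_n/C_n$.
\end{proof}

Han \cite{Han} shows that the fiber translation length $d_\alpha$ equals $1/K$ in every dimension. So for a closed fibered hyperbolic $n$-manifold, both the distance between successive fibers and the volume per unit area of a fiber are controlled by the entropy:
\[
d_\alpha\le\frac{C_n}{t_n}\ent_\phi,\qquad\frac{\vol(M)}{\operatorname{Area}(F)}\le\frac{C_n}{t_n}\ent_\phi .
\]

\end{document}
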